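\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\cof}{cof}
\def\p{\partial}
\def\B{\mathbb{B}}
\def\R{\mathbb{R}}
\def\bu{\mathbf{u}}
\def\bw{\mathbf{w}}
\def\bn{\mathbf{n}}
\def\lW{\langle W\rangle}
\def\T{\mathcal{T}}
\newcommand{\nn}[1]{[\![#1]\!]}

\begin{document}
\title[Birth of the transonic shock]{Choking and the birth of the transonic shock in a de Laval nozzle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in a fixed planar or three dimensional axisymmetric de Laval nozzle, the family of steady Euler flows predicted by Courant and Friedrichs. As the receiver pressure falls from the reservoir value, the flow is first subsonic and then chokes. A shock of zero strength then appears at the throat and moves monotonically down the divergent part. The nozzle varies slowly, and its radius satisfies $R(x)-R(0)\le\delta^4x^4$. We also prove that the exponent four cannot be lowered. For a slender smooth nozzle with a throat of finite order, the Courant--Friedrichs picture is therefore true if and only if the profile has zero curvature at the throat. The main point is a formulation of the shock problem whose estimates remain uniform when the shock strength and the ellipticity vanish together.
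\end{abstract}
\maketitle

\section{Introduction and main results}

Steady flows of an inviscid gas in $\R^{1+d}$, $d=1,2$, satisfy the full Euler system
\begin{equation}\label{euler}
\dv(\rho\bu)=0,\qquad \dv(\rho\bu\otimes\bu)+\nabla P=0,\qquad \dv(\rho B\bu)=0.
\end{equation}
Here $\rho$ is the density and $\bu=(u_1,u')$ is the velocity, with $q=|\bu|$. The pressure is $P=\gamma^{-1}\rho^\gamma e^S$, where $\gamma>1$ and $S$ is the entropy. The sound speed, the Mach number and the Bernoulli function are
\[
c=(\gamma P/\rho)^{1/2},\qquad M=q/c,\qquad B=\frac{q^2}2+\frac{c^2}{\gamma-1}.
\]

Let gas pass from a reservoir at pressure $P_0$, through a de Laval nozzle, into a receiver at pressure $P_e$. Courant and Friedrichs \cite[Section 147]{CF} described the flow as follows. If $P_e$ is close to $P_0$, the flow is subsonic, and its mass flux grows as $P_e$ decreases. At a critical pressure $P_c$ the throat becomes sonic and the nozzle is choked. For $P_e<P_c$ the flow in the convergent part no longer changes. The gas becomes supersonic behind the throat and returns to subsonic speed through a shock, which starts at the throat and moves toward the exit as $P_e$ is lowered. This description rests on the quasi-one dimensional model, which is studied in \cite{Liu,EGM,OS}.

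For multidimensional flows, the parts of this picture have been treated separately. Subsonic potential flows up to a critical mass flux were obtained in \cite{XX,DXY}. Transonic shocks for potential flows were studied in \cite{ChF,XY}. For the Euler system with given exit pressure, Li, Xin and Yin \cite{LXY09,LXY13} proved the stability of radial shocks in planar divergent nozzles, and Weng, Xie and Xin \cite{WXX} treated perturbed cones with swirl. Almost flat nozzles were considered in \cite{FX}, and nonsymmetric perturbations in \cite{WeX,We}. In these works on shocks the flow is supersonic at the entrance, and the solution is close to a fixed shock of positive strength.

The closest earlier result is due to Wang and Xin \cite{WX19}. They constructed planar shock-free potential flows with a straight sonic line, near a throat where the wall curvature is $o(x^2)$. They also showed that this flatness is almost necessary for $C^2$ flows of that kind. See \cite{Wa} for the supersonic part in the borderline geometry, and \cite{WX21} for the sonic points of planar subsonic-sonic flows. To our knowledge, the passage from subsonic flow, through choking, to flows with a shock has not been established in any nozzle. In this paper we establish it for a class of nozzles, and we determine the order of flatness of the throat that it requires.

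The nozzle is
\[
\Omega=\{(x,x')\in\R\times\R^d:\ -L_0<x<L,\ |x'|<R(x)\},\qquad R=1+h,
\]
where $L_0>0$ and $L\ge1$. The function $h$ is continuous, smooth for $x\ne0$, and $h(0)=0$. We assume that, for some $K\ge1$ and all $x\neq0$,
\begin{equation}\label{H1}
0<h\le K,\qquad h\le Kxh',\qquad |x^ih^{(i)}|\le Kh\quad(1\le i\le20).
\end{equation}
For the existence theorem we also assume that
\begin{equation}\label{H2}
\eta(x):=\frac{h(x)^{1/4}}{|x|}\le\delta,\qquad \eta(x_1)\le K\eta(x_2)\quad\text{for }0<x_1<x_2.
\end{equation}
A flow is called \emph{symmetric} if it is invariant under the orthogonal maps of $x'$. For $d=2$ this means axisymmetric without swirl.

We choose units in which the reservoir gas has $S=0$ and $B=B_0:=\frac{\gamma+1}{2(\gamma-1)}$. A state with $B=B_0$ is subsonic exactly when $q<1$. With $\Theta=e^{S/(\gamma-1)}$, it satisfies
\begin{equation}\label{state}
\rho=\frac{\varrho(q)}{\Theta},\quad P=\frac{p(q)}{\Theta},\qquad
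\varrho(q)=\Big(\frac{\gamma+1}2-\frac{\gamma-1}2q^2\Big)^{\frac1{\gamma-1}},\quad p=\frac{\varrho^\gamma}\gamma .
\end{equation}
The reservoir pressure is $P_0=p(0)$. The boundary conditions are
\begin{equation}\label{bc}
\begin{cases}
B=B_0,\quad S=0,\quad \rho u_1=\mu R(-L_0)^{-d}&\text{at }x=-L_0,\\
\bu\cdot\bn=0&\text{on the wall},\\
P=P_e&\text{at }x=L.
\end{cases}
\end{equation}
The constant $\mu>0$ is unknown, so that $P_e$ is the only parameter. The mass flux is $\mu|\B|$, where $\B$ is the unit ball of $\R^d$.

A \emph{transonic shock} will mean a compact $C^1$ hypersurface $\Sigma$ with boundary on the wall, which separates the inlet from the exit and is crossed by the gas from the inlet side. The flow has continuous one-sided limits on $\Sigma$, which satisfy the Rankine--Hugoniot conditions, $S^+>S^-$, and $M^->1>M^+$. The \emph{strength} of the shock is $\sup_\Sigma(P^+/P^--1)$.

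\begin{definition}
A \emph{Courant--Friedrichs family} consists of uniformly bounded weak solutions $(\rho,\bu,P)$ of \eqref{euler}, \eqref{bc}, one for each $P_e$ in an interval $[P_1,P_0)$. They have $B\equiv B_0$, are continuous near the inlet and the exit, and depend continuously on $P_e$ in $L^1(\Omega)$. In addition, there is $P_c\in(P_1,P_0)$ such that
\begin{enumerate}
\item[(a)] for $P_e>P_c$ the flow is subsonic and irrotational, with $S=0$;
\item[(b)] for $P_e<P_c$ it contains a transonic shock with $S^-=0$, whose strength tends to zero as $P_e\uparrow P_c$.
\end{enumerate}
\end{definition}

Constants below depend only on $\gamma$ and $K$, and $a\approx b$ means $C^{-1}b\le a\le Cb$.

\begin{theorem}\label{main}
There are $\delta_0,C_0>0$ such that every nozzle satisfying \eqref{H1} and \eqref{H2} with $\delta\le\delta_0$ has a Courant--Friedrichs family of symmetric flows. On each side of the shock, if there is one, the flow is continuous up to the boundary and $C^1$ away from the wall. The family has the following properties.
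\begin{enumerate}
\item[(i)] The map $P_e\mapsto\mu$ is a decreasing $C^1$ diffeomorphism of $(P_c,P_0)$ onto $(0,1)$. For $P_e\le P_c$ one has $\mu=1$.
\item[(ii)] For $P_e=P_c$ the flow is sonic on the section $x=0$ and subsonic elsewhere.
\item[(iii)] There is a flow $\Psi^-$ in $\Omega$ which equals the flow in {\rm(ii)} for $x\le0$ and is supersonic for $x>0$. For every $P_e<P_c$, the solution equals $\Psi^-$ ahead of the shock $\Sigma$ and is subsonic behind it.
\item[(iv)] Let $\Sigma$ meet the wall at $x=x_s$. Then $P_e\mapsto x_s$ is a decreasing $C^1$ diffeomorphism of $[P_1,P_c)$ onto $(0,(1-C_0\delta)L]$. Different shocks are disjoint, and $|x-x_s|\le C_0\delta^2x_s$ on $\Sigma$.
\item[(v)] For all $P_e\in[P_1,P_c)$ and at all points of $\Sigma$,
\begin{equation}\label{law}
-\frac{dP_e}{dx_s}\approx\frac{h(x_s)^{3/2}}{x_s\,h(L)^{1/2}},\qquad
\frac{P^+}{P^-}-1\approx h(x_s)^{1/2}\approx h(L)^{1/6}(P_c-P_e)^{1/3}.
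\end{equation}
\end{enumerate}
\end{theorem}

Our second result shows that the exponent in \eqref{H2} is sharp. It needs neither a smallness assumption nor any further regularity of the flows.

\begin{theorem}\label{sharp}
Assume \eqref{H1} and $h\le Kx^2$. If the nozzle has a Courant--Friedrichs family, symmetric or not, then
\[
\limsup_{x\uparrow0}\frac{h(x)}{x^4}\le C.
\]
If the flows are symmetric, the same bound holds as $x\downarrow0$.
\end{theorem}

\begin{corollary}
Let $h_0\in C^\infty([-1,1])$ vanish to finite order at $0$, with $xh_0'(x)>0$ for $x\ne0$. For $0<\epsilon\le1$ consider either the slender nozzle $R=1+h_0(\epsilon x)$, $|x|<1/\epsilon$, or the almost flat nozzle $R=1+\epsilon h_0(x)$, $|x|<1$. If $h_0''(0)=0$, a Courant--Friedrichs family exists for all small $\epsilon$. If $h_0''(0)>0$, it exists for no $\epsilon$.
\end{corollary}

Indeed, the order of vanishing is even, and \eqref{H1} holds uniformly in $\epsilon$. If the order is at least four, then \eqref{H2} holds with $\delta=C\epsilon$ and $\delta=C\epsilon^{1/4}$, respectively.

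\begin{remark}
We prove uniqueness only for the subsonic parts of the flows, and only near the quasi-one dimensional approximation (Proposition \ref{fixed}). Shocks within distance $C_0\delta L$ of the exit are not treated. For a curved throat, Theorem \ref{sharp} does not exclude shocks of positive strength further downstream, nor a transition through local supersonic zones.
\end{remark}

Let us explain the main ideas. A shock at $x_s$ has strength of order $\sigma=h(x_s)^{1/2}$. The quantity $1-M^2$ behind it is also of order $\sigma$, while the entropy jump, which links the shock position to $P_e$, is only of order $\sigma^3$. Stability estimates around a fixed shock thus give no information as $x_s\to0$.

We take the positions of the streamlines as unknowns, labelled by the invertible Lagrangian coordinate of \cite{WXX}. We measure their displacement in units of $\sigma^2$ and the axial distance in units of $\sigma^{1/2}$. The throat is then at infinity, and the equation is a small perturbation of the Laplace or the wave equation, with $\eta$ as the small parameter. The conditions on the wall, the shock and the exit all give Dirichlet data. As in \cite{LXY09}, we first prescribe where the shock meets the wall and then prove that the exit pressure is monotone. To detect an effect of order $\sigma^3$, we combine a weighted estimate for the derivative of the solution with the exact mass balance at the exit.

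Section 2 contains the reformulation, and Section 3 the construction of the supersonic flow. In Section 4 we solve the subsonic problems and prove Theorem \ref{main}. Theorem \ref{sharp} is proved in Section 5.

\section{The reformulation of the nozzle problem}

In Sections 2--4 we assume \eqref{H1} and \eqref{H2}, with $\delta$ small.

\subsection{Lagrangian formulation}
A scalar function of $y\in\B$ is called symmetric if it is radial, and a vector field if it has the form $g(|y|)y$. In Sections 2--4, $\nabla$ and $\dv$ act in $y$, while $D$, $\Dv$ and $\Delta$ act in all variables. A symmetric field $w$ is a gradient, so $\nabla\dv w=\Delta_yw$.

Let $X(x,\cdot)$ be a symmetric diffeomorphism of $\B$ onto the cross section at $x$, with $X=Ry$ on $\p\B$. The curves $x\mapsto(x,X(x,y))$ will be the streamlines. Given $\mu>0$ and a radial function $\Theta(y)$, put
\[
W=X_x,\quad \lW=(1+|W|^2)^{1/2},\quad J=\det\nabla X,\quad \nu=\mu\Theta,\quad A(q)=\frac1{q\varrho(q)} .
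\]
Note that $p'=-1/A$. Define a flow at the point $(x,X(x,y))$ by \eqref{state} and
\begin{equation}\label{area}
\nu A(q)\lW=J,\qquad \bu=q\,(1,W)/\lW .
\end{equation}
The first relation says that $\rho u_1J=\mu$. Hence the mass equation holds. So do the energy equation and the slip condition. Since $\dv\cof\nabla X=0$, where $\cof F=(\det F)F^{-T}$, the transverse momentum equation is
\begin{equation}\label{lag}
\p_x\Big(\frac{qW}{\lW}\Big)+\dv\Big(\frac{p(q)}\nu\cof\nabla X\Big)=0 .
\end{equation}
The momentum equation in the direction of $\bu$ holds because $B$ and $S$ are constant on streamlines. As $u_1>0$, a solution $X\in C^2$ of \eqref{lag} with $\Theta\in C^1$ gives a $C^1$ solution of \eqref{euler}. If $\Theta$ is constant, this flow is irrotational by Crocco's identity and symmetry. The inlet condition becomes $X=Ry$, $\Theta=1$.

Next we consider the shock. If gas with $\Theta=1$ meets a shock with normal Mach number $M_n>1$, the classical jump relations \cite{CF} give $\Theta=\Theta_*(M_n)$ behind it, where
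\begin{equation}\label{loss}
\Theta_*(1)=1,\qquad \frac{d\log\Theta_*}{dM_n}=\frac{4\gamma(M_n^2-1)^2}{M_n(2\gamma M_n^2-\gamma+1)((\gamma-1)M_n^2+2)} .
\end{equation}
They also give $P^+/P^--1=\frac{2\gamma}{\gamma+1}(M_n^2-1)$.

\begin{lemma}\label{RH}
Let $X^-$ describe a flow with $\mu=\Theta=1$, and let $(X,\nu)$ describe a subsonic flow with $\mu=1$ in $x\ge\xi(y)$. Put $\Xi(y)=X^-(\xi(y),y)$ and $\Sigma=\{(\xi(y),\Xi(y))\}$. Suppose that the first flow has $M_n>1$ on $\Sigma$, and that on $x=\xi(y)$
\begin{equation}\label{jump}
X=X^-,\qquad [u_1]\nabla\xi+(\nabla\Xi)^T[u']=0,\qquad \nu=\Theta_*(M_n),
\end{equation}
where brackets denote the jump. Then the Rankine--Hugoniot and entropy conditions hold on $\Sigma$.
\end{lemma}

\begin{proof}
By the first condition, the mass flux through a surface element is, on either side, $\rho u_1\det(\nabla\Xi-W\otimes\nabla\xi)\,dy=\rho u_1J\,dy=dy$. By the second, the tangential velocity is continuous. Thus the downstream state has the same $B$, $\Theta$, tangential velocity and normal mass flux $\rho u_n$ as the state given by the classical jump relations. Both states have $0<u_n<c$. When the first three quantities are fixed, $d(\rho u_n)/du_n=\rho(1-u_n^2/c^2)$ is positive on this interval. Hence the two states coincide.
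\end{proof}

\subsection{The background flows}
The function $A$ has a nondegenerate minimum $A(1)=1$ and no other critical point, and it tends to infinity at both ends of its domain. There is therefore a smooth function $Q(\nu,s)$, for $\nu>0$ and $s\in\R$, with
\[
\nu(A(Q)-1)=s^2,\qquad Q(\nu,0)=1,\qquad Q_s<0.
\]
The first relation in \eqref{area} reads $q=Q(\nu,s)$ with $s^2=J/\lW-\nu$. The flow is subsonic for $s>0$ and supersonic for $s<0$.

The quasi-one dimensional approximation is
\[
X=Ry,\qquad \nu=\nu_0=\text{const},\qquad s=\pm\sigma,\qquad \sigma(x):=(R(x)^d-\nu_0)^{1/2}.
\]
We use it in four cases.
\begin{enumerate}
\item[(A)] Subsonic flow on $(-L_0,L)$, with $0<\nu_0<1$.
\item[(B)] Subsonic flow on $(-L_0,0)$ or on $(0,L)$, with $\nu_0=1$.
\item[(C)] Supersonic flow on $(0,L)$, with $\nu_0=1$. We write $\bar q(x)=Q(1,-\sigma)$ for the approximate speed in this case, and $\bar M(x)$ for its Mach number.
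\item[(D)] Subsonic flow on $(x_s,L)$, with $0<x_s\le(1-C_0\delta)L$ and $\nu_0=\Theta_*(\bar M(x_s))$.
\end{enumerate}
In the first three cases $\Theta=1$ and $\mu=\nu$. In case (D), $\mu=1$ and $\Theta=\nu(y)$. The lower sign in $\pm$ always refers to case (C).

In case (A) we have $\sigma^2\ge h$. In the other cases
\begin{equation}\label{sigh}
\sigma^2\approx h .
\end{equation}
This is clear in (B) and (C). In (D), Prandtl's relation says that the speed behind a normal shock at $x_s$ is $1/\bar q$. Conservation of mass then gives $\nu_0A(1/\bar q)=R^d$ at $x_s$, so $\sigma(x_s)^2\approx(\bar q(x_s)-1)^2\approx h(x_s)$. Now \eqref{sigh} follows for $x\ge x_s$. By \eqref{H1} it also holds for $x\ge(1-C^{-1})x_s$, with $C$ large.

To include small mass fluxes, we define functions of $(\nu,s)$ by
\[
(U,\Pi)=\Big(\frac Q\nu,\frac{p(Q)-P_0}{\nu^2}\Big)\ \text{ in case (A)},\qquad
(U,\Pi)=\Big(Q,\frac{p(Q)}\nu\Big)\ \text{ otherwise}.
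\]
Since $\nu$ is constant in case (A), equation \eqref{lag} is in all cases equivalent to
\begin{equation}\label{lag2}
\p_x(UW/\lW)+\dv(\Pi\cof\nabla X)=0.
\end{equation}
The exit pressure is constant exactly when $\Pi$ is constant at $x=L$. In all cases $\Pi_s=-U_s/(\nu+s^2)$.

The identity $Q\varrho(Q)=\nu/(\nu+s^2)$ shows that in case (A) both $U$ and $\Pi$ extend smoothly across $\nu=0$ for $s>0$, with $U(0,s)=1/(\varrho(0)s^2)$. Also $1\le\nu_0+\sigma^2\le(1+K)^d$. Thus $(\nu_0,\pm\sigma)$ stays in a fixed compact set, near which $U$ and $\Pi$ are smooth and $U$ and $\Pi_s$ are positive. A bar on these functions denotes the value at $(\nu_0,\pm\sigma)$.

\subsection{The stretched coordinate}
Define a length $\ell(x)$ and a coordinate $t$ by
\[
\ell^2=\frac{2\sigma\bar U}{R^{2d-2}\bar\Pi_s},\qquad \frac{dt}{dx}=\frac1\ell ,
\]
and put
\[
k=\frac{\bar U\sigma^2}{\ell},\quad \kappa=\frac{\sigma^2}{\ell^2},\quad b_1=\frac{\ell R'}{\sigma^2},\quad b_2=\p_t\log\sigma^2,\quad b_3=\p_t\log k .
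\]
In case (A) only, the symbol $\eta$ will stand for the constant $\delta$.

\begin{lemma}\label{slow}
One has $\ell^2\approx\kappa\approx\sigma$. If $F$ is one of $R,\sigma,\ell,k,\eta$, then
\[
|\p_t^i\log F|+|\p_t^{i-1}(b_1,b_2,b_3)|\le C\eta^i .
\]
Here $1\le i\le3$ in case {\rm(A)}, and $1\le i\le20$ in the other cases, in which also $\ell\approx\eta|x|$.
\end{lemma}

\begin{proof}
The quantities $R$, $\bar U$ and $\ell^2/\sigma$ are smooth positive functions of $(\nu_0,\sigma)$ on a compact set. Since $\p_t=\ell\p_x$, the bounds for $R,\sigma,\ell,k$ and the $b$'s follow from
\[
\sigma^{i/2}|h^{(i)}|\le C\eta^i\sigma^2 .
\]
In cases (B)--(D) we have $\sigma^{1/2}\approx\eta|x|$ by \eqref{sigh}. This inequality and the bounds for $\eta$ then follow from \eqref{H1}. In case (A), $|h^{(i)}|\le K\delta^ih^{1-i/4}\le K\delta^i\sigma^{2-i/2}$ for $i\le3$. This also shows that $h$ is $C^3$ across $x=0$.
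\end{proof}

In cases (B) and (C) the throat corresponds to $|t|=\infty$. In case (A) the length of the $t$-interval is bounded below, because $L\ge1$. In case (D) we take $t=0$ at $x_s$. Since $\ell\le C\delta x$, we can fix $C_0$ so large that the exit lies at some $t=T\ge2$.

Now write
\[
X=Ry+\sigma^2w(t,y),\qquad \nu=\nu_0+\sigma^2E,
\]
and introduce
\[
V=w_t+b_1y+b_2w,\qquad n=\kappa|V|^2,\qquad j=\dv w+(d-1)\sigma^2R^{-1}\det\nabla w .
\]
Then $W=\sigma^2V/\ell$, $|W|^2=\sigma^2n$ and $J=R^d+\sigma^2R^{d-1}j$. Hence $s=\pm\sigma\sqrt{1+g}$, where
\begin{equation}\label{g}
g=\frac{R^{d-1}j}{\sqrt{1+\sigma^2n}}+\frac{R^d}{\sigma^2}\Big(\frac1{\sqrt{1+\sigma^2n}}-1\Big)-E .
\end{equation}
Set
\[
H=\frac{U}{\bar U\lW},\qquad G=\pm\frac{2(\Pi-\bar\Pi)}{\sigma R^{d-1}\bar\Pi_s}.
\]
We may replace $\Pi$ by $\Pi-\bar\Pi$ in \eqref{lag2}. After division by $k/\ell=\frac12\sigma R^{2d-2}\bar\Pi_s$, the equation becomes
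\begin{equation}\label{eq}
(\p_t+b_3)(HV)\pm\dv\big(G\cof(I+\sigma^2R^{-1}\nabla w)\big)=0,\qquad w=0\ \text{ for }|y|=1 .
\end{equation}

The function $g$ is smooth in $(j,n,E,\nu_0,\sigma)$, including at $\sigma=0$. So are $\Pi-\bar\Pi$ and $H-1$ for small $(j,n,E)$, and both vanish at $\sigma=0$. Therefore $G$ and $(H-1)/\sigma$ are smooth functions of these five variables, with uniformly bounded derivatives, and
\begin{equation}\label{GH}
G=j+O(j^2+|n|+|E|),\qquad H=1+\sigma\,O(|j|+|n|+|E|).
\end{equation}
In particular, the leading part of \eqref{eq} is $w_{tt}\pm\Delta_yw$, uniformly up to the sonic state.

\section{The supersonic flow behind the throat}

In case (C), equation \eqref{eq} is a quasilinear wave equation which must be solved from $t=-\infty$.

\begin{proposition}\label{super}
In case {\rm(C)}, problem \eqref{eq} with $E=0$ has a symmetric solution such that $|D^\beta w|\le C\eta^2$ for $|\beta|\le6$.
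\end{proposition}

\begin{proof}
\emph{Step 1. A scalar equation.} Put $r=|y|$, $w=z(t,r)y$ and $v=z_t+b_1+b_2z$. Then \eqref{eq} reads
\begin{equation}\label{scalar}
(\p_t+b_3)(Hv)=(1+\sigma^2z/R)^{d-1}\,r^{-1}(G_j\,j_r+G_n\,n_r).
\end{equation}
Here $j=dz+rz_r+(d-1)\sigma^2R^{-1}z(z+rz_r)$ and $n=\kappa r^2v^2$, so that
\begin{gather*}
r^{-1}j_r=(1+\sigma^2z/R)^{d-1}\Big(z_{rr}+\frac{d+1}rz_r\Big)+(d-1)\frac{\sigma^2}Rz_r^2,\\
r^{-1}n_r=2\kappa v(v+rv_r).
\end{gather*}
In the rest of this proof, $y$ ranges over the unit ball of $\R^{d+2}$. We replace $r\p_r$ by $y\cdot\nabla$, $z_r^2$ by $|\nabla z|^2$, and $z_{rr}+(d+1)z_r/r$ by $\Delta_yz$. This turns \eqref{scalar} into a rotation invariant quasilinear equation with smooth coefficients.

At $z=0$ we have $v=b_1=O(\eta)$. By \eqref{GH}, at $z=0$ we also have $H=1+O(\eta^2)$, $G_j=1+O(\eta^2)$ and $H_j,H_n=O(\sigma)$. Recall that $\kappa=O(\sigma)$. The equation therefore has the form
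\begin{equation}\label{wave}
z_{tt}-\Delta_yz+(b_2+b_3)z_t=f(t,y)+\sum_{|\beta|\le2}a_\beta(t,y,z,Dz)D^\beta z .
\end{equation}
By Lemma \ref{slow}, the $a_\beta$ have bounded derivatives, and
\begin{equation}\label{coef}
a_\beta(t,y,0,0)=O(\sigma\eta+\eta^2),\qquad f=O(\eta^2),\qquad f_t=O(\eta^3),
\end{equation}
together with their derivatives up to order twelve.

\emph{Step 2. Approximate solutions.} Multiply $f$ by $\theta(x/x_0)$, where $x_0>0$ is small and $\theta$ is smooth, with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. This preserves \eqref{coef}, since $\ell\approx\eta x$. We solve \eqref{wave} with $z=0$ for $x\le x_0$ and for $|y|=1$. Write
\[
\nn{z}_m(t)=\sum_{i\le m}\|\p_t^iz(t)\|_{H^{m-i}}.
\]
We use the local theory of the Dirichlet problem for quasilinear wave equations in smooth bounded domains \cite{ST,Koch}: smooth compatible data give a unique smooth solution, which continues as long as $\nn z_{10}$ stays below a fixed small number. By uniqueness, $z$ is radial.

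Suppose that $\nn z_{10}\le N\eta^2$ up to some time, with $N\ge1$. We show that then $\nn z_{10}\le C_1\eta^2$, with $C_1$ independent of $N$ and $x_0$, provided that $N\delta$ is small.

\emph{Step 3. The energy estimate.} Let $\Lambda=\sigma k^{1/2}\approx h^{7/8}$, so that $2\Lambda_t=(b_2+b_3)\Lambda$ and $\Lambda_{tt}=O(\eta^2)\Lambda$. The function $\psi=\Lambda z$ satisfies $\nn\psi_{10}\approx\Lambda\nn z_{10}$ and
\[
\psi_{tt}-\Delta_y\psi=\Lambda f+\sum_{|\beta|\le2}c_\beta D^\beta\psi,\qquad \nn{c_\beta}_9\le\varepsilon:=C(\sigma\eta+N\eta^2)\le C\eta .
\]
Here and below, products are estimated by the embedding $H^3\subset L^\infty$ in dimension $d+2\le4$.

Apply $\p_t^9$ and multiply by $\p_t^{10}\psi$, which vanishes on the boundary. The commutators and lower order terms are bounded in $L^2$ by $C\varepsilon\nn\psi_{10}$. We obtain an energy $\mathcal E\approx\|D\p_t^9\psi\|_{L^2}$ with
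\[
\mathcal E'\le C\varepsilon\nn\psi_{10}+C\Lambda\eta^3 .
\]
Next apply the estimate for the Dirichlet Laplacian to $\p_t^i\psi$, for $i=8,7,\dots,0$ in turn. This gives
\[
\nn\psi_{10}\le C\big(\mathcal E+\nn{\psi_{tt}-\Delta_y\psi}_8\big)\le C\big(\mathcal E+\Lambda\eta^2+\varepsilon\nn\psi_{10}\big).
\]
Consequently,
\begin{equation}\label{energy}
\nn\psi_{10}\le C(\mathcal E+\Lambda\eta^2),\qquad \mathcal E'\le C\varepsilon\mathcal E+C\Lambda\eta^3 .
\end{equation}

We have $\eta\,dt\approx dx/x$, and $\sigma/x\le C\sigma'$ by \eqref{H1}. Thus the integral of $\varepsilon\,dt$ between $x_1$ and $x$ is at most $C+CN\delta\log(x/x_1)$. By \eqref{H2},
\[
(\Lambda\eta^2)(x_1)\le C(x_1/x)^{7/2}(\Lambda\eta^2)(x)\qquad\text{for }x_1<x .
\]
If $N\delta$ is small, Gronwall's inequality now yields
\[
\mathcal E\le C\int_0^x\frac{x}{x_1}(\Lambda\eta^2)(x_1)\frac{dx_1}{x_1}\le C(\Lambda\eta^2)(x).
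\]
With \eqref{energy}, this proves the claim of Step 2.

Take $N=2C_1+1$ and then $\delta$ small. By continuity, the approximate solutions exist up to $x=L$ and satisfy $\nn z_{10}\le C_1\eta^2$. Their derivatives up to order seven are then $O(\eta^2)$. As $x_0\to0$, a subsequence converges locally in $C^6$ to the required solution.
\end{proof}

We denote the corresponding map $X$ by $X^-$ and its Mach number by $M^-$.

\section{Iteration scheme and proof of Theorem \ref{main}}

We treat cases (A), (B) and (D) together. If the interval contains the inlet, we require $w=0$ there. If it contains the exit, we require that $G$ be independent of $y$ there. The value of the exit pressure is left free for the moment.

\subsection{Fixing the shock front}
Consider case (D), and write $\sigma_s=\sigma(x_s)$, $\eta_s=\eta(x_s)$. In the variables of this case put
\[
w^-=(X^--Ry)/\sigma^2,\qquad V^-=w^-_t+b_1y+b_2w^-\qquad(|t|\le1).
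\]
By \eqref{sigh} and Lemma \ref{slow}, the functions $\sigma$ and $\ell$ of cases (C) and (D) have ratios which are comparable to one and have bounded derivatives. Proposition \ref{super} and \eqref{g} therefore give
\begin{equation}\label{up}
\|w^-\|_{C^6}\le C\eta_s^2,\qquad \|V^-\|_{C^5}\le C\eta_s,\qquad \Big\|\frac{M^--1}{\bar M-1}-1\Big\|_{C^5}\le C\eta_s^2 .
\end{equation}

Let the shock be $t=\zeta(y)$, with $\zeta$ radial and small. Then
\[
\nabla\xi=\ell\nabla\zeta,\qquad \nabla\Xi=RI+\sigma^2(\nabla w^-+V^-\otimes\nabla\zeta).
\]
The first two conditions in \eqref{jump} become
\begin{equation}\label{S12}
w=w^-(\zeta(y),y),\qquad
\nabla\zeta=Z:=\frac{\kappa}{u_1^--u_1^+}(\nabla\Xi)^T(u_1^+V-u_1^-V^-).
\end{equation}
The factor $\kappa/(u_1^--u_1^+)$ is bounded together with its derivatives. Indeed, $(1-u_1^+)/\sigma$ is a smooth function of $(j,n,E,\nu_0,\sigma)$, by the argument used for $G$. It is bounded below for small $(j,n,E)$, because $Q_s<0$. In the same way $(u_1^--1)/\sigma$ is positive and bounded in $C^5$, and $\kappa\approx\sigma$.

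For the third condition, let $\phi$ be the angle between $\bu^-$ and the normal of $\Sigma$, so that $M_n=M^-\cos\phi$. The scalar products of $(1,X_x^-)$ with the tangent vectors $\p_{y_i}(\xi,\Xi)$ form the vector
\[
\ell\,\big(\nabla\zeta+\kappa(\nabla\Xi)^TV^-\big).
\]
The induced metric on $\Sigma$ is close to $R^2I$. Hence $1-\cos\phi$ is a quadratic form in this vector, with coefficients bounded in $C^5$. Since $\ell^2\approx\bar M-1$, it follows from \eqref{up} that
\begin{equation}\label{m}
m:=\frac{M_n-1}{\bar M(x_s)-1}=m_0(\zeta)+m_1(\zeta,y,\nabla\zeta),\qquad m_0(t)=\frac{\bar M-1}{\bar M(x_s)-1}.
\end{equation}
Here $m_1(t,y,\vartheta)$ is a sum of the monomials $\eta_s^{2-|\beta|}\vartheta^\beta$, $|\beta|\le2$, multiplied by functions bounded in $C^5$. By \eqref{H1},
\begin{equation}\label{m0}
m_0(0)=1,\qquad m_0'\approx\eta_s,\qquad |m_0^{(i)}|\le C\eta_s^i\quad(1\le i\le5).
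\end{equation}
In particular $M_n>1$. By \eqref{loss}, the third condition in \eqref{jump} takes the form
\begin{equation}\label{S3}
\nu=\nu_0+\sigma_s^3\,e(m),\qquad e(1)=0,\quad e'\approx1,
\end{equation}
where $e$ has uniformly bounded derivatives near $m=1$. From now on, \eqref{S3} defines $\nu$, and hence $E$, in terms of $\zeta$.

Fix a smooth function $\chi(\tau)$, equal to $1$ near $0$ and to $0$ for $\tau\ge1$. The map
\[
\Phi(\tau,y)=(\tau+\chi(\tau)\zeta(y),y)
\]
sends $(0,T)\times\B$ onto the subsonic region. We keep the name $w$ for $w\circ\Phi$. Thus, in $V,G,H$ and in the matrix
\[
F=\big(HV,\ G\cof(I+\sigma^2R^{-1}\nabla w)\big),
\]
the derivative $Dw$ is replaced by $Dw(D\Phi)^{-1}$, and the coefficients are evaluated at $\tau+\chi\zeta$. By the Piola identity, for symmetric $w$ equation \eqref{eq} is equivalent to
\begin{equation}\label{pde}
\Delta w=\Dv f+f_*,
\end{equation}
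where
\[
f=(w_\tau,(\dv w)I)-F\cof D\Phi,\qquad f_*=-(\det D\Phi)\,b_3HV .
\]
In cases (A) and (B) we use the same formulas with $\zeta=0$, $\tau=t$ and $E=0$.

\subsection{The linear problem}
Fix $\alpha=1/2$; any $\alpha\in(0,1)$ would do. For a function on $\B$ or on a cylinder over $\B$, let $\mathsf d=1-|y|$ and define
\[
|f|_0=\|f\|_{C^\alpha}+\sup\mathsf d^{1-\alpha}|Df|
+\sup_{a\ne b}\min(\mathsf d_a,\mathsf d_b)\frac{|Df(a)-Df(b)|}{|a-b|^\alpha},
\qquad |w|_1=|w|_0+|Dw|_0 .
\]
These are the usual weighted H\"older norms \cite{GH}. Both define Banach algebras. Composition with a $C^5$ function is a $C^1$ map in either norm.

Let $\mathcal I$ be an interval whose length is bounded below. We write $|f|_{i,\tau}$ for the norm on $(\mathcal I\cap(\tau-1,\tau+1))\times\B$, and put
\[
\|f\|_{i,\omega}=\sup_{\tau\in\mathcal I}\,|f|_{i,\tau}/\omega(\tau).
\]
The weight $\omega>0$ will always satisfy $|(\log\omega)'|\le1$. If $\mathcal I$ is unbounded, we take $\omega\equiv1$.

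\begin{lemma}\label{linear}
Let $\|(f,f_*)\|_{0,\omega}<\infty$. At each finite end $a$ of $\mathcal I$, let $g_a$ be given, with $|g_a|_1<\infty$ and $g_a=0$ on $\p\B$. Then \eqref{pde} has a unique bounded solution in $\mathcal I\times\B$ with $w=0$ for $|y|=1$ and $w(a,\cdot)=g_a$. It satisfies
\[
\|w\|_{1,\omega}\le C\Big(\|(f,f_*)\|_{0,\omega}+\sum_a|g_a|_1/\omega(a)\Big),
\]
with $C$ independent of $\mathcal I$ and $\omega$. Symmetric data give a symmetric solution.
\end{lemma}

\begin{proof}
Uniqueness follows by expansion in the Dirichlet eigenfunctions of $\B$, and it implies the symmetry. Subtracting the products of the $g_a$ with cutoff functions of $\tau$, we may assume that $g_a=0$.

We first bound $w$ in $C^{1,\alpha}$. Write $f=(f_0,f')$, where $f_0$ is paired with $\p_\tau$, and suppose that $0$ is the left end of $\mathcal I$. Extend $f'(0,\cdot)$ to a $C^\alpha$ function on $\R^d$, and let $\varphi_\tau$ be its mollification at scale $\tau$. With a cutoff $\chi_0$ equal to $1$ near $0$, replace $f$ by
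\[
\Big(f_0-\int_\tau^\infty\chi_0(\varsigma)\dv\varphi_\varsigma\,d\varsigma,\ \ f'-\chi_0\varphi_\tau\Big).
\]
This does not change $\Dv f$. The new field is still bounded in $C^\alpha$. To see this for the integral, use $|\nabla^i\dv\varphi_\varsigma|\le C\varsigma^{\alpha-1-i}\|f'\|_{C^\alpha}$ for $i=0,1$, and split at $\varsigma=|y-\tilde y|$. After the same change at the right end, $f'$ vanishes at the ends.

Extend the data to $\R\times\B$ by repeated reflection in the ends, evenly for $f_0$ and $\omega$, and oddly for $f'$ and $f_*$. Then $f$ is locally $C^\alpha$ and $f_*$ is bounded. The first Dirichlet eigenvalue of $\B$ is at least $\pi^2/4>(3/2)^2$. Hence, by the energy estimate with an exponential weight, data supported in a unit cylinder around $\tau_0$ give an $H_0^1$ solution whose local $H^1$ norms decay like $e^{-3|\tau-\tau_0|/2}$. We sum over a partition of unity and apply the local boundedness and $C^{1,\alpha}$ estimates for equations in divergence form \cite[Sections 8.6, 8.10, 8.11]{GT}. This gives a solution with the weighted $C^{1,\alpha}$ bound. By uniqueness it is odd about the ends, so it vanishes there.

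Finally, around a point at distance $\mathsf d$ from the wall, take a ball of radius a small fixed multiple of $\mathsf d$. It meets the boundary at most in a flat end. In this ball $w$ differs from its first order Taylor polynomial by $O(\mathsf d^{1+\alpha})$. The scaled Schauder estimate for the difference, with the original data, bounds the remaining terms of $|w|_{1,\tau}$.
\end{proof}

We need two more operators on $\B$. For a symmetric field $Z$, let $\mathcal PZ$ be the radial function with gradient $Z$ which vanishes on $\p\B$. For a radial function $a$ with mean value $\bar a$, let
\[
(\mathcal Da)(y)=y\int_0^1(a(\theta y)-\bar a)\,\theta^{d-1}d\theta .
\]
This is the unique symmetric field with divergence $a-\bar a$, and it vanishes on $\p\B$. We have $|\mathcal PZ|_1\le C|Z|_0$ and $|\mathcal Da|_1\le C|a|_0$. Away from the origin, the second bound follows from the radial differential equation. Near the origin it follows from the interior Schauder estimate, because $\mathcal Da$ is the gradient of a function with Laplacian $a-\bar a$. The condition that $G$ be constant at the exit is equivalent to
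\begin{equation}\label{exit}
w=\mathcal D(\dv w-G)\quad\text{at the exit}.
\end{equation}

\subsection{The iteration scheme}
Let $\bw=(w,\zeta)$ be symmetric and small, with $w=0$ on the wall. Define $\T\bw=(\T_1\bw,\T_2\bw)$ as follows. The component $\T_1\bw$ is the solution in Lemma \ref{linear} with $f$ and $f_*$ computed from $\bw$. Its data at the ends are $0$ at the inlet, $w^-(\zeta(y),y)$ at the shock, and the right side of \eqref{exit} at the exit. The second component, present only in case (D), is $\T_2\bw=\mathcal PZ$.

The small fixed points of $\T$ are exactly the small solutions of our boundary value problems, with $\zeta=0$ on $\p\B$ in case (D). In that case we call a weight \emph{admissible} if, in addition,
\[
\omega(0)=1,\qquad \omega\ge K^{-1}\omega_s,\qquad\text{where }\omega_s:=(\sigma_s/\sigma)^3 .
\]
By Lemma \ref{slow} and \eqref{H2}, the weights $1$, $\eta/\eta_s$ and $\omega_s$ are admissible. In cases (A) and (B) there is no additional condition. With a constant $C_*\ge1$ to be chosen, put
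\[
\|\bw\|_\omega=C_*\|w\|_{1,\omega}+|\zeta|_1,
\]
and write $\|\bw\|$ when $\omega\equiv1$.

\begin{proposition}\label{fixed}
There are $C_*$ and $r_0>0$ such that the following holds for small $\delta$, uniformly in cases {\rm(A)}, {\rm(B)} and {\rm(D)}. On the ball $\|\bw\|\le r_0$ the map $\T$ is $C^1$, and
\begin{equation}\label{contr}
\|\T'(\bw)\dot\bw\|_\omega\le\tfrac12\|\dot\bw\|_\omega
\end{equation}
for every admissible weight. It has a unique fixed point in this ball, and the fixed point satisfies $\|\bw\|\le C\delta$. In case {\rm(D)} it also satisfies
\begin{equation}\label{fine}
|w|_{1,\tau}\le C\eta(\tau),\qquad |\zeta|_1\le C\eta_s,\qquad \|\T'(\bw)(0,1)\|_{\omega_s}\le C\eta_s .
\end{equation}
\end{proposition}

\begin{proof}
Let $Y=(w,Dw,\chi\zeta,D(\chi\zeta))$ and $\mathcal N=(f,f_*,\dv w-G)$. By \eqref{GH} and Lemma \ref{slow}, $\mathcal N$ is a smooth function of $(Y,E)$ whose derivatives, as functions of $(\tau,y)$, are bounded in $|\cdot|_{0,\tau}$. Together with \eqref{up}--\eqref{S3}, this shows that $\T$ is $C^1$.

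If the $b$'s were zero and $\sigma$ were constant, then $\mathcal N$ and $\p_Y\mathcal N$ would vanish at $(Y,E)=0$, by \eqref{GH}. By Lemma \ref{slow}, both are in fact $O(\eta)$ there. Denoting by a dot the derivative in the direction $\dot\bw$, we obtain
\begin{equation}\label{N}
|\dot{\mathcal N}|_{0,\tau}\le C\big(\eta+|Y|_{0,\tau}+|E|_{0,\tau}\big)|\dot Y|_{0,\tau}+C|\dot E|_{0,\tau}.
\end{equation}
In case (D) we have $\sigma_s^3/\sigma^2\le C\omega_s$, so \eqref{m}--\eqref{S3} give
\begin{equation}\label{E}
|E|_{0,\tau}\le C(\eta_s+|\zeta|_1)^2\omega_s(\tau),\qquad
|\dot E|_{0,\tau}\le C(\eta_s+|\zeta|_1)|\dot\zeta|_1\,\omega_s(\tau).
\end{equation}
By \eqref{up}, the derivative of the datum $w^-(\zeta(y),y)$ has norm at most $C\eta_s^2|\dot\zeta|_1$. The field $Z$ is a combination of $V$ and $V^-$, with coefficients whose derivatives are bounded. At $\tau=0$ we have $V=w_\tau+b_1y+b_2w$, which depends on $\zeta$ only through $b_1$ and $b_2$. Hence
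\begin{equation}\label{Z}
|\dot Z|_0\le C|\dot w|_{1,0}+C(\eta_s+|Y|_{0,0})|\dot\zeta|_1 .
\end{equation}

With Lemma \ref{linear}, these estimates show that on the ball
\begin{align*}
\|\T_1'\dot\bw\|_{1,\omega}&\le C_2(\delta+r_0)\big(\|\dot w\|_{1,\omega}+|\dot\zeta|_1\big),\\
|\T_2'\dot\bw|_1&\le C_2\|\dot w\|_{1,\omega}+C_2(\delta+r_0)|\dot\zeta|_1,
\end{align*}
where $C_2\ge1$ does not depend on $C_*$. Choose $C_*=4C_2$, and then $r_0$ and $\delta$ small. This gives \eqref{contr}. Since $\|\T0\|\le C\delta\le r_0/2$ for small $\delta$, the contraction principle gives the fixed point and its bound.

In case (D), take $\omega=\eta/\eta_s$. Then $\|\T0\|_\omega\le C\eta_s$, and \eqref{contr} gives $\|\bw\|_\omega\le C\eta_s$. These are the first two bounds in \eqref{fine}. For $\dot\bw=(0,1)$ the function $\dot Y$ is supported in $\tau\le1$, and near this set $\eta$, $Y$ and $E$ are all $O(\eta_s)$. The last bound now follows from \eqref{N}--\eqref{Z} and Lemma \ref{linear}.
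\end{proof}

\subsection{Proof of Theorem \ref{main}}
Each solution in Propositions \ref{super} and \ref{fixed} has $\nabla X$ close to $RI$. It therefore defines an Euler flow as in Section 2.1. It remains to assemble these flows into a family.

\emph{Step 1. The choked flows.} In cases (B) and (C) we have $X-Ry=O(\sigma^2)$, $q-1=O(\sigma)$ and $W=O(\sigma^{3/2})$. Locally uniformly away from the wall, the first derivatives of these quantities in $(t,y)$ obey the same bounds. Since $\p_x=\ell^{-1}\p_t$ and $\ell\approx\sigma^{1/2}$, their first derivatives in $(x,y)$ tend to zero at the throat.

Thus the two flows of case (B) join along $x=0$ to a solution which is continuous in $\overline\Omega$ and $C^1$ away from the wall. This is the flow in (ii), and we define $P_c$ to be its exit pressure. In the same way, its convergent part joins the flow of case (C). This gives $\Psi^-$.

\emph{Step 2. The subsonic flows.} Case (A) gives a subsonic irrotational flow for every $\mu=\nu_0\in(0,1)$. To differentiate in $\mu$, keep the variables attached to $\nu_0$ and take $\nu=\nu_0+\lambda$, that is, $E=\lambda/\sigma^2$. For small $|\lambda|$ the fixed point is a $C^1$ function of $\lambda$. Written in the variables attached to $\nu_0+\lambda$, it still has norm less than $r_0$. By uniqueness, it is the flow of case (A) with that flux.

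Let a dot denote $d/d\lambda$ at $\lambda=0$. By \eqref{contr} and \eqref{N} with $\omega=\sigma^{-2}$, we have $|\dot w|_{1,\tau}\le C\sigma^{-2}$. Hence $|W||\dot W|\le C\sigma^3\delta\sigma^{-2}\le C\delta$. At the exit the speed is a constant $q_e$. The mean value of $J$ is $R^d$, so \eqref{area} gives
\[
\nu A(q_e)\int_\B\lW\,dy=|\B|R(L)^d .
\]
Therefore $\frac{d}{d\nu}\log A(q_e)=-1/\nu+O(\delta)<0$. Since $A'<0$ and $p'<0$ on $(0,1)$, it follows that $dP_e/d\mu<0$. As $\mu\to0$, we have $q_e=\mu U\to0$ and so $P_e\to P_0$.

\emph{Step 3. The motion of the shock.} For each $x_s$, case (D) and Lemma \ref{RH} give a solution which equals $\Psi^-$ ahead of a transonic shock meeting the wall at $x_s$. By \eqref{fine} and \eqref{m},
\begin{equation}\label{strength}
|\xi-x_s|\le C\eta_s\ell(x_s)\le C\delta^2x_s,\qquad P^+/P^--1\approx M_n-1\approx\sigma_s .
\end{equation}
We enlarge $C_0$, if necessary, so that it exceeds this constant $C$.

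Keep the variables attached to $x_s$, and solve $\bw=\T\bw+(0,\lambda)$ for small $\lambda$. The solution is $C^1$ in $\lambda$. It describes a flow satisfying the same equation and the same conditions on the shock and the exit, but with the shock meeting the wall at the point $\tilde x_s$ where $t=\lambda$.

Now rewrite this flow in the variables attached to $\tilde x_s$. The two functions $\sigma$, and the two functions $\ell$, have ratios comparable to one with bounded derivatives. The change of variables preserves $y$, and its differential is bounded in the norms $|\cdot|_{0,\tau}$. The new unknown therefore has norm at most $C(\delta+|\lambda|)\le r_0$. By uniqueness, it is the solution attached to $\tilde x_s$. In particular, $P_e$ and $\xi$ are $C^1$ functions of $x_s$.

At $\lambda=0$ we have $(I-\T')(\dot\bw-(0,1))=\T'(0,1)$. By \eqref{contr} and \eqref{fine},
\begin{equation}\label{dot}
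|\dot\zeta-1|_1\le C\eta_s,\qquad |\dot w|_{1,\tau}\le C\eta_s(\sigma_s/\sigma)^3 .
\end{equation}
Thus $\xi(y)$ is strictly increasing in $x_s$ on every streamline of $\Psi^-$, and different shocks are disjoint. By \eqref{m}, \eqref{m0}, \eqref{fine} and \eqref{dot}, we have $\dot m=m_0'(\zeta)+O(\eta_s^2)\approx\eta_s$. Hence \eqref{S3} gives
\begin{equation}\label{nudot}
\dot\nu(y)\approx\sigma_s^3\eta_s\qquad\text{for every }y\in\B .
\end{equation}

\emph{Step 4. The exit pressure.} At the exit, \eqref{area} and \eqref{state} give the exact relations
\[
\int_\B\nu A(q)\lW\,dy=|\B|R(L)^d,\qquad p(q)=\nu P_e .
\]
The second gives $\dot q=-A(\dot\nu P_e+\nu\dot P_e)$. Differentiating the first, and using $A'<0$, we find
\[
-\dot P_e\int_\B\nu^2A|A'|\lW\,dy
=\int_\B\dot\nu A\,(1+\nu P_e|A'|)\lW\,dy+\int_\B\nu A\,\frac{W\cdot\dot W}{\lW}\,dy .
\]
Here $|A'|\approx1-q\approx\sigma(L)$. By \eqref{nudot}, the first integral on the right is comparable to $\sigma_s^3\eta_s$. Since $W=\sigma^2V/\ell$ and $V=O(\delta)$, the bound \eqref{dot} gives
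\[
|W||\dot W|\le C\sigma(L)^3\,\delta\,\eta_s\,\big(\sigma_s/\sigma(L)\big)^3=C\delta\sigma_s^3\eta_s .
\]
For small $\delta$ the last integral can therefore be absorbed, and $-\dot P_e\approx\sigma_s^3\eta_s/\sigma(L)$. Since $d\tilde x_s/d\lambda=\ell(x_s)\approx\eta_sx_s$, this is the first relation in \eqref{law}.

\emph{Step 5. Matching at the critical pressure.} Let $\mu\uparrow1$ in case (A), or $x_s\downarrow0$ in case (D). Then $\nu$ and $\nu_0$ tend to $1$ uniformly. On compact sets not meeting $x=0$, the functions $\sigma$ and $\ell$ converge smoothly to those of case (B), and $\Phi$ is eventually the identity. By Proposition \ref{fixed}, every sequence has a subsequence along which $X$ converges in $C^1$ on these sets, up to the boundary. The limit solves the problem of case (B), with $\|\bw\|\le C\delta$. By uniqueness it is the flow of Step 1.

Thus $P_e\to P_c$ in both limits. Together with Steps 2--4, this proves (i)--(iv), where $P_1$ is the exit pressure for $x_s=(1-C_0\delta)L$. The flows are uniformly bounded, and they depend continuously on $P_e$ at each point off the throat and the shock. Hence they are continuous in $L^1(\Omega)$. Finally, $h/x\approx h'$, so integration of the first relation in \eqref{law} gives
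\[
P_c-P_e\approx h(x_s)^{3/2}h(L)^{-1/2}.
\]
With \eqref{strength}, this proves (v) and shows that the strength tends to zero as $P_e\uparrow P_c$. \qed

\section{The necessity of a flat throat}

We first identify the flow at the critical pressure.

\begin{lemma}\label{critical}
In any Courant--Friedrichs family, the flow with $P_e=P_c$ satisfies $\bu=D\varphi$ for a Lipschitz function $\varphi$, and $q\le1$, $\rho=\varrho(q)$, $\mu=1$.
\end{lemma}

\begin{proof}
All assertions except the last follow by letting $P_e\downarrow P_c$. Since $q\varrho(q)\le1$ and $\min R=1$, we have $\mu\le1$.

Now let $P_e\uparrow P_c$. The strength tends to zero, so $M_n\to1$ and $|\bu^+-\bu^-|\to0$ uniformly on $\Sigma$. Since $q^+<1<q^-$ and $S^-=0$, the quantities $q^-$, $c^-$ and $\rho^-$ tend to $1$. Hence the normal mass flux $\rho^-c^-M_n$ tends to $1$ uniformly. Every line parallel to the axis with $|x'|<1$ meets $\Sigma$, so the area of $\Sigma$ is at least $|\B|$. Thus $\liminf\mu\ge1$. As $\mu$ is a fixed multiple of $\int_\Omega\rho u_1$, it is continuous in $P_e$, and the lemma follows.
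\end{proof}

For this flow, the nonnegative function $1-\rho u_1$ has an integral of order $h(x)$ over the section at $x$. If $h$ is much larger than $x^4$, we show that almost all of this integral would have to come from a thin layer at the wall. An energy estimate then excludes such a layer.

\begin{proof}[Proof of Theorem \ref{sharp}]
\emph{Step 1. Preliminaries.} In this proof $\nabla$ acts in $x'$. For the flow in Lemma \ref{critical}, put
\[
\psi=x-\varphi,\qquad f=1-\rho u_1,\qquad \mathbf F=(1,0)-\rho\bu=(f,\rho\nabla\psi).
\]
Then $\Dv\mathbf F=0$, and $\mathbf F\cdot\bn=n_1$ on the wall, in the weak sense. Also $\psi_x\ge0$ and $\rho\ge1$. From $f=(1-q\varrho(q))+\rho(q-u_1)$ and $1-q\varrho(q)\approx(1-q)^2$ we obtain
\begin{equation}\label{pt}
f\approx|D\psi|^2,\qquad |\rho-1|\le C|D\psi|,\qquad \mathbf F\cdot D\psi\ge C^{-1}(\psi_x^3+|\nabla\psi|^2).
\end{equation}
Because $\mu=1$, for almost every $x$,
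\begin{equation}\label{defect}
\int_{|x'|<R(x)}f\,dx'=|\B|(R^d-1)\approx h(x).
\end{equation}
By \eqref{pt} and \eqref{defect}, $\psi$ is constant on the section $x=0$. We take this constant to be zero.

The flow is automatically symmetric for $x<0$. Indeed, let $\tilde\varphi$ be obtained from $\varphi$ by an orthogonal map of $x'$. Both functions satisfy the same equation and the same flux conditions on the inlet and the wall, and both vanish at $x=0$. Test with $\varphi-\tilde\varphi$, extended by zero to $x>0$. The strict monotonicity of $\bu\mapsto\varrho(|\bu|)\bu$ on $|\bu|\le1$ gives $\varphi=\tilde\varphi$ for $x<0$.

The map $(x,\varphi)\mapsto(-x,-\varphi)$ exchanges the two sides of the throat. It therefore suffices to treat a symmetric flow in $x>0$. Fix a small $l>0$ and put $h_l=h(l)$. We may assume that $h_l\ge l^4$. By hypothesis $h_l\le Kl^2$ and $h(4l)\le4^Kh_l$.

\emph{Step 2. An interior estimate.} For $|x'|<1$, the function $\psi$ is nonnegative and nondecreasing in $x$. By \eqref{pt} and \eqref{defect},
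\[
\|\psi(x,\cdot)\|_{L^2(\B)}\le Clh_l^{1/2}\qquad(x\le4l).
\]
For $0<r\le1$, test $\Dv\mathbf F=0$ with $(r^2-|x'|^2)_+$ between the sections $0$ and $x$. Write $\rho\nabla\psi=\nabla\psi+O(f)$, and integrate the first term by parts. For almost every $x\le4l$ this gives
\begin{align}
\int f\,(r^2-|x'|^2)_+\,dx'+2r\int_0^x\!\!\int_{|x'|=r}\psi
&\le 2d\int_0^x\!\!\int_\B\psi+C\int_0^x\!\!\int_\B f\notag\\
&\le Cl^2h_l^{1/2}.\label{inner}
\end{align}
By symmetry and monotonicity, the second term on the left controls $\psi$ pointwise:
\begin{equation}\label{sup}
|\psi|\le Clh_l^{1/2}\qquad\text{for }0<x\le3l,\quad \tfrac12\le|x'|\le R(x).
\end{equation}
For $|x'|>1$ we have used $|\nabla\psi|\le1$ and $h(3l)\le Clh_l^{1/2}$.

\emph{Step 3. An energy estimate near the wall.} Choose a cutoff $\chi$ which equals $1$ where $x\le2l$ and $|x'|\ge3/4$, and vanishes where $x\ge3l$ or $|x'|\le1/2$. We may take $|\chi_x|\le C/l$ and $|\nabla\chi|\le C$. Test the equation for $\mathbf F$ with $\psi\chi^2$ in $x>0$.

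The integral of $|n_1|$ over the part $0<x<3l$ of the wall is at most $Ch_l$. By \eqref{sup}, the wall term is thus at most $Clh_l^{3/2}$. Using \eqref{pt}, Young's inequality, \eqref{defect} and \eqref{sup}, we find
\begin{align}
\int\chi^2(\psi_x^3+|\nabla\psi|^2)
&\le C\int\big(|\psi|f|\chi_x|+\psi^2|\nabla\chi|^2\big)+Clh_l^{3/2}\notag\\
&\le C(lh_l^{3/2}+l^3h_l)\le Clh_l^{3/2}.\label{cacc}
\end{align}

\emph{Step 4. Conclusion.} For $0<\epsilon\le1/4$, let $\mathcal L$ be the part of $\Omega$ where $0<x<2l$ and $|x'|>1-\epsilon$. Each line parallel to the axis meets $\mathcal L$ in an interval. Hence \eqref{sup} gives $\int_{\mathcal L}\psi_x\le C(\epsilon+h_l)lh_l^{1/2}$. By \eqref{pt}, \eqref{cacc} and the Cauchy--Schwarz inequality,
\[
\int_{\mathcal L}f\le C\Big(\int_{\mathcal L}\psi_x\Big)^{1/2}\Big(\int_{\mathcal L}\psi_x^3\Big)^{1/2}+C\int_{\mathcal L}|\nabla\psi|^2
\le C(\epsilon+h_l)^{1/2}\,lh_l .
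\]
By \eqref{inner} with $r=1$, the integral of $f$ over the rest of $\Omega\cap\{0<x<2l\}$ is at most $C\epsilon^{-1}l^3h_l^{1/2}$. By \eqref{defect}, the sum of the two integrals is at least $C^{-1}lh_l$. Therefore
\[
1\le C(\epsilon+h_l)^{1/2}+C\epsilon^{-1}l^2h_l^{-1/2}.
\]
Fix $\epsilon$, depending only on $\gamma$ and $K$, so that the first term is at most $1/2$ for all small $l$. Then $h(l)\le Cl^4$, which proves the theorem.
\end{proof}

\end{document}
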